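\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\CA{{\mathcal A}}
\def\CN{{\mathcal N}}
\def\CQ{{\mathcal Q}}
\def\re{\operatorname{Re}}
\def\ve{\varepsilon}

\begin{document}

\title[Dimension-free direct and inverse theorems]
{Dimension-free direct and inverse theorems on the unit sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Direct and inverse theorems for best polynomial approximation on $S^d$ are
proved with constants that do not depend on the dimension. For all reflection
invariant weights and $1\le p\le\infty$, the constants depend only on the order
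of the modulus of smoothness, but the two theorems use different steps. For
the surface measure and $1<p<\infty$, the direct theorem holds at the optimal
step $\sqrt{d/(n(n+d-1))}$ if and only if $p\le2$, and the inverse theorem
holds at this step if and only if $p\ge2$. The proofs show that the Gaussian
form of the heat smoothing conjecture of Mendel and Naor is true exactly for
exponents at least $2$, and that the Bernstein--Markov conjecture of Eskenazis
and Ivanisvili is false for $1<p<2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $S^d$, $d\ge2$, be the unit sphere of $\RR^{d+1}$. A finite reflection
group with positive roots $R_+$ and an invariant multiplicity function
$\kappa\ge0$ determine the weight
$h_\kappa(x)=\prod_{v\in R_+}|\langle x,v\rangle|^{\kappa_v}$. We write
$\|\cdot\|_{\kappa,p}$ for the $L^p$ norm with respect to the probability
measure proportional to $h_\kappa^2d\omega$, where $L^\infty$ stands for
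$C(S^d)$. We write $E_n(f)_{\kappa,p}$ for the distance from $f$ to the space
$\Pi_n$ of polynomials of degree at most $n$. Functions on $S^d$ are real
valued, and the index $\kappa$ is omitted when $\kappa=0$. Let
$L=-\Delta_{h,0}$, where $\Delta_{h,0}$ is the spherical $h$-Laplacian. On the
$h$-harmonics of degree $n$ it has the eigenvalue
$$
 \mu_n=n(n+2\lambda),\qquad \lambda=\sum_{v\in R_+}\kappa_v+\frac{d-1}2 .
$$
We put $\Lambda=2\lambda+1$, so that $\Lambda=d$ for the surface measure.

Building on the work of Rustamov \cite{Rus} for $\kappa=0$, Xu \cite{X} used
spherical means $T_\theta=T_\theta^\kappa$ adapted to the weight to define
$$
 \omega_r(f;t)_{\kappa,p}=\sup_{0<\theta\le t}\|(I-T_\theta)^{r/2}f\|_{\kappa,p}.
$$
He proved that this modulus is equivalent to the $K$-functional
$$
 K_r(f;t)_{\kappa,p}=\inf_g\big\{\|f-g\|_{\kappa,p}+t^r\|L^{r/2}g\|_{\kappa,p}\big\},
$$
and that, for $1\le p\le\infty$,
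\begin{equation}\label{eq:xu}
 E_n(f)_{\kappa,p}\le c\,\omega_r(f;\tfrac1n)_{\kappa,p},\qquad
 \omega_r(f;\tfrac1n)_{\kappa,p}\le c\,n^{-r}\sum_{k=0}^n(k+1)^{r-1}E_k(f)_{\kappa,p}.
\end{equation}
The theory has since been refined by strong converse inequalities \cite{BDD}
and by sharp Jackson inequalities \cite{DDT}; see \cite{DX} for an account.
Best constants for $r=2$ and $p=\infty$ are studied in \cite{So}. In these
results the constants depend on $d$, and on $\kappa$ if there is a weight. We
ask what remains of \eqref{eq:xu} when this dependence is not allowed.

For all weights, all $1\le p\le\infty$ and all real $r>0$, we show that
$\omega_r(f;t)_{\kappa,p}$ is equivalent to $K_r(f;t/\sqrt\Lambda)_{\kappa,p}$
for $t\le1$, with constants that depend only on $r$. With constants of the same
kind, the inverse theorem holds at the step $1/n$, and the direct theorem holds
at the step $\Lambda/n$ once $n$ exceeds a fixed multiple of $\Lambda$. For
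$p=1$ the latter step cannot be reduced.

In $L^2$ there is no gap between the two steps. Both theorems hold at
$$
 \theta_n=\sqrt{\Lambda/\mu_n},
$$
and no step of smaller order is possible in a direct theorem for any $p$
(Remark \ref{rem:opt}). One would like the same to be true for all
$1<p<\infty$. Our main result, Theorem \ref{thm:main}, decides this for the
surface measure. With $c$ independent of $d$, $n$ and $f$, the inequality
$$
 E_{n-1}(f)_p\le c\,\omega_r(f;\theta_n)_p
$$
holds if and only if $p\le2$, and the matching inverse theorem holds if and
only if $p\ge2$. The positive half of the direct theorem comes from the
explicit estimate
$$
 E_{n-1}(f)_p\le\big((p-1)\,n(n+d-1)\big)^{-r/2}\|L^{r/2}f\|_p,\qquad 1<p\le2 .
$$

As $d\to\infty$, these statements turn into two known problems about the
Ornstein--Uhlenbeck operator $\CN$ in Gaussian space. The first is the Gaussian
form of a question of Mendel and Naor \cite{MN} on the discrete cube: is
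$\|\CN g\|_q\ge c_qn\|g\|_q$, in all dimensions, for $g$ orthogonal to
$\Pi_{n-1}$? Its semigroup version is called the heat smoothing conjecture.
Positive answers were known for $n=1$ \cite{HMO}, and in one dimension or for
analytic polynomials \cite{EI3}. In general, only a smaller power of $n$ had
been obtained \cite{MN,EI2}. We prove the conjecture in Gaussian space for
$q\ge2$. We disprove it for $1<q<2$, which disproves it on the cube as well.

The second problem is the conjecture of Eskenazis and Ivanisvili \cite{EI1}
that $\|\nabla P\|_p\le c_p\sqrt n\|P\|_p$ for $P\in\Pi_n$. Kosov \cite{Ko}
proved it for even $p$. Chen, Chewi, Lu and Zhang \cite{CCLZ} proved it for all
$p\ge2$, showed that it fails for $p=1$, and left open the range $1<p<2$, where
they expected it to hold. We show that it fails there. The positive half of our
inverse theorem is a consequence of their result. The other three parts of the
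main theorem are, to our knowledge, new.

Two questions are left open. We do not know whether the direct theorem at the
step $\theta_n$, $1<p<2$, holds uniformly for all weights $h_\kappa$. We also do
not know the exact growth of the constants in the ranges where they are
unbounded; our examples give powers of $\log n$.

Section 2 contains the results that hold for all weights. The Gaussian problems
are treated in Section 3 and the main theorem is proved in Section 4. Section 5
gives its consequences on the unit ball and on the simplex.

\section{Modulus of smoothness and $K$-functional}

In this section $1\le p\le\infty$, the indices $\kappa,p$ are suppressed, and
$\alpha=r/2>0$. The constants $c$ depend only on the exponents of the operators
involved, never on $d$, $\kappa$ or $p$. The constants $C$ are absolute.

\subsection{Multipliers and spherical means}
A multiplier with symbol $(b_k)$ multiplies the $h$-harmonic component of
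degree $k$ by $b_k$. Multipliers commute and preserve $\Pi_n$. Functions of a
multiplier are defined through its symbol, and identities between multipliers
can be checked on the symbols. We use three facts from \cite[Section 2.2]{X}:
$T_\theta$ has the symbol $C_k^\lambda(\cos\theta)/C_k^\lambda(1)$, it satisfies
$\|T_\theta\|\le1$, and
$$
 I-T_\theta=L\int_0^\theta(\sin s)^{-2\lambda}\int_0^sT_u(\sin u)^{2\lambda}\,du\,ds .
$$
Let $\rho(\theta)$ be the value of the double integral with $T_u$ replaced by
$1$. Then
\begin{equation}\label{eq:G}
 I-T_\theta=\rho(\theta)LG_\theta,
\end{equation}
where $G_\theta$ is an average of the $T_u$, $u\le\theta$, and has a nonnegative
symbol. Applying \eqref{eq:G} to each of these $T_u$ gives
\begin{equation}\label{eq:H}
 I-G_\theta=\rho(\theta)LH_\theta,\qquad\|H_\theta\|\le1 .
\end{equation}
For $s\le1$, the integral $\Lambda\int_0^s(\sin u)^{2\lambda}du$ lies between
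$(\sin s)^\Lambda$ and $(\sin s)^\Lambda/\cos s$. Hence
\begin{equation}\label{eq:rho}
 C^{-1}\theta^2/\Lambda\le\rho(\theta)\le C\theta^2/\Lambda,\qquad0<\theta\le1,
\end{equation}
and $\rho(\theta)\sim\theta^2/(2\Lambda)$ as $\theta\to0$. If $\rho(\theta)=s/j$
and $j\to\infty$, then $T_\theta^j\to e^{-sL}$ on polynomials, so that
$\|e^{-sL}\|\le1$. The next lemma, which is standard in semigroup theory,
therefore applies to the positive multiples of $L$. It also applies to
$I-T_\theta$.

\begin{lem}\label{lem:B}
Let $B$ be a multiplier with nonnegative symbol and $\|e^{-sB}\|\le1$ for
$s>0$. Let $Q=B(I+B)^{-1}$ and $0<\beta<\beta'$. Then
$\|(I+B)^{-\beta}\|\le1$, $\|Q^\beta\|\le c$, and
\begin{gather}
 c^{-1}\|Q^\beta f\|\le\inf_g\{\|f-g\|+\|B^\beta g\|\}\le c\|Q^\beta f\|,\label{eq:real}\\
 \|B^\beta g\|\le c\big(s^\beta\|g\|+s^{\beta-\beta'}\|B^{\beta'}g\|\big),\qquad s>0.\label{eq:mom}
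\end{gather}
\end{lem}

\begin{proof}
The operator $(I+B)^{-\beta}$ is an average of the $e^{-sB}$. The binomial
series shows that $\|(I-T)^\beta\|\le c$ whenever $\|T\|\le1$, and this applies
to $T=(I+B)^{-1}$. The first inequality in \eqref{eq:real} follows from
$Q^\beta f=Q^\beta(f-g)+(I+B)^{-\beta}B^\beta g$.

Take an integer $k\ge\beta'$ and let $V=(I-Q^k)^k$. Then $V=(I+B)^{-k}Y$ and
$I-V=Q^kY'$, where $Y$ and $Y'$ are polynomials in $Q$ that depend only on $k$.
Thus
$$
 B^\beta V=Q^\beta(I+B)^{\beta-k}Y,\qquad
 B^\beta(I-V)=B^{\beta'}Q^{k+\beta-\beta'}(I+B)^{\beta-\beta'}Y'.
$$
The choice $g=Vf$ completes the proof of \eqref{eq:real}. Adding the two
identities gives \eqref{eq:mom} for $s=1$, and we may replace $B$ by $B/s$.
\end{proof}

\begin{lem}\label{lem:G}
For $\beta>0$ and $0<\theta\le1$, $\|G_\theta^\beta\|\le c$.
\end{lem}

\begin{proof}
We may assume $0<\beta<1$. Let $G=G_\theta$, $B=\rho(\theta)L$ and
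$A=I-T_\theta=BG$. The operator $U=Q^{1-\beta}(I+B)^{-\beta}$ satisfies
$\|U\|\le c$, and so does $G^\beta Q=A^\beta U$. The formula
$b^\beta=\frac{\sin\pi\beta}\pi\int_0^\infty s^{\beta-1}b(s+b)^{-1}ds$, applied
to the symbols of $A$ and $B$, gives
$$
 (I-G^\beta)(I+B)^{-1}=\frac{\sin\pi\beta}\pi\,U
 \int_0^\infty s^\beta(I-G)(s+A)^{-1}(s+B)^{-1}ds .
$$
The integrand has norm at most $2s^{\beta-2}$. By \eqref{eq:H}, its norm is
also at most $2s^{\beta-1}$. It remains to use $I=Q+(I+B)^{-1}$.
\end{proof}

\begin{thm}\label{thm:equiv}
For $r>0$ and $0<t\le1$, with $c$ depending only on $r$,
$$
 c^{-1}K_r(f;t/\sqrt\Lambda)\le\omega_r(f;t)\le c\,K_r(f;t/\sqrt\Lambda).
$$
\end{thm}

\begin{proof}
The upper bound follows from \eqref{eq:rho}, Lemma \ref{lem:G} and
$$
 (I-T_\theta)^\alpha f=(I-T_\theta)^\alpha(f-g)+\rho(\theta)^\alpha G_\theta^\alpha L^\alpha g.
$$
For the lower bound let $B=\rho(t)L$, $G=G_t$, $u=Q^\alpha f$ and
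$\omega=\omega_r(f;t)$. By \eqref{eq:rho} and \eqref{eq:real}, it is enough to
show that $\|u\|\le c\,\omega$. Fix an integer $k>\alpha$. We have
$$
 G^ku=G^{k-\alpha}(I+B)^{-\alpha}(I-T_t)^\alpha f,\qquad I-G=Q(H_t+I-G),
$$
and therefore $\|u\|\le c\,\omega+3k\|Qu\|$. Since
$Qu=Q(I-G)u+(I+B)^{-1}(I-T_t)u$,
$$
 \|Qu\|\le3\sup_{\theta\le t}\|(I-T_\theta)u\|\le c\,s\|u\|+c\,s^{-\alpha}\omega .
$$
The last step is \eqref{eq:mom} for $I-T_\theta$, with the exponents $1$ and
$1+\alpha$. A small value of $s$, depending only on $r$, finishes the proof.
\end{proof}

\subsection{Direct and inverse theorems for all weights}
We first record the usual passage from a Bernstein inequality to an inverse
theorem.

\begin{lem}\label{lem:inv}
Let $a_k>0$ be nondecreasing with $a_{2k}\le4a_k$. If $\|LP\|\le a_k\|P\|$ for
all $k\ge1$ and $P\in\Pi_k$, then
$$
 K_r(f;a_n^{-1/2})\le c\,a_n^{-\alpha}\sum_{k=1}^nk^{-1}a_k^\alpha E_{k-1}(f).
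$$
\end{lem}

\begin{proof}
Iterating the hypothesis and using \eqref{eq:mom} with $s=a_k$, we get
$\|L^\alpha P\|\le c\,a_k^\alpha\|P\|$ for $P\in\Pi_k$. Let $P_j$ be a best
approximation to $f$ of degree $2^j-1$, and let $2^J\le n<2^{J+1}$. Taking
$g=P_J=P_0+\sum_{j=1}^J(P_j-P_{j-1})$, we bound the $K$-functional by
$c\,a_n^{-\alpha}\sum_{j=0}^Ja_{2^j}^\alpha E_{2^j-1}(f)$. The term with index
$j$ is at most $c\sum_{2^{j-1}<k\le2^j}k^{-1}a_k^\alpha E_{k-1}(f)$.
\end{proof}

\begin{thm}\label{thm:all}
There is an absolute constant $C_0$ such that, for all $d$, $\kappa$,
$1\le p\le\infty$ and $r>0$,
$$
 E_n(f)\le c\,\omega_r(f;\Lambda/n),\qquad n\ge C_0\Lambda,
$$
and
$$
 \omega_r(f;1/n)\le c\,n^{-r}\sum_{k=1}^nk^{r-1}E_{k-1}(f),\qquad n\ge1,
$$
where $c$ depends only on $r$.
\end{thm}

\begin{proof}
We use a positive kernel with small second moment, as Newman and Shapiro
\cite{NS} did. The orthonormal Gegenbauer polynomials satisfy
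$xp_k=b_{k+1}p_{k+1}+b_kp_{k-1}$, where
$$
 4b_k^2=1-\frac{\lambda(\lambda-1)}{(k+\lambda)(k+\lambda-1)},
 \quad\text{so that}\quad2b_k\ge1-\lambda^2/k^2 .
$$
Let $\ell=\lfloor n/4\rfloor$ and
$J=\big(\sum_{k=0}^{\ell}\sin(\pi k/\ell)\,p_{\ell+k}\big)^2$. Let $\sigma$ be
the probability measure on $[0,\pi]$ proportional to
$J(\cos\theta)(\sin\theta)^{2\lambda}d\theta$. The recurrence gives
$\int\cos\theta\,d\sigma\ge(1-\lambda^2/\ell^2)\cos(\pi/\ell)$, whence
$\int\theta^2d\sigma\le C\Lambda^2/n^2$. The operator $V=\int T_\theta\,d\sigma$
maps into $\Pi_n$.

Put $\tau=\Lambda/n^2$ and $B=\tau L$. For $\theta\le1$ we write
$I-T_\theta=Q(\tau^{-1}\rho(\theta)G_\theta+I-T_\theta)$. It follows that
$I-V=QY+Y'$, where $Y,Y'$ are multipliers with $\|Y\|\le C$ and
$\|Y'\|\le2\sigma((1,\pi])\le1/2$, provided that $C_0$ is large. Since
multipliers preserve $\Pi_n$,
$$
 E_n(f)=E_n(f-Vf)\le CE_n(Qf)+\tfrac12E_n(f).
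$$
Iteration gives $E_n(f)\le(2C)^k\|Q^kf\|\le c\|Q^\alpha f\|$ for
$k=\lceil\alpha\rceil$. The direct theorem now follows from \eqref{eq:real} and
Theorem \ref{thm:equiv}.

If $P\in\Pi_k$, then $\theta\mapsto T_\theta P$ is a vector valued trigonometric
polynomial of degree at most $k$, bounded in norm by $\|P\|$. Its second
derivative at $0$ is $-LP/\Lambda$. The classical Bernstein inequality yields
$\|LP\|\le\Lambda k^2\|P\|$, which for $\kappa=0$ goes back to Kamzolov
\cite{Kam}. Lemma \ref{lem:inv} and Theorem \ref{thm:equiv} give the inverse
theorem.
\end{proof}

\begin{rem}
The step $\Lambda/n$ has the right order when $\kappa=0$ and $p=1$. Let
$n\ge d$ and $\delta=d/(100n)$. A cap of radius $\delta$ centered at $e$ has
measure at most $\delta^d/2$, and
$\|P\|_\infty\le\dim\Pi_n\,\|P\|_1\le2(6n/d)^d\|P\|_1$ for $P\in\Pi_n$. So the
cap carries less than $1/100$ of $\|P\|_1$. For $k>\alpha$, the probability
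density $f=(I+sL)^{-k}\delta_e$ satisfies
$\int(1-\langle x,e\rangle)f\le ksd$. If $s$ is a small multiple of
$\delta^2/d$, then $f$ has mass at least $3/4$ in the cap, and
$E_n(f)_1\ge1/2$. On the other hand $\|L^\alpha f\|_1\le cs^{-\alpha}$, so that
$\omega_r(f;t)_1\le c(t/\delta)^r$.
\end{rem}

\section{Best approximation for the Gaussian measure}

Let $\gamma$ be the standard Gaussian measure on $\RR^N$, with norms
$\|\cdot\|_{\gamma,p}$ and best approximations $E_n(f)_{\gamma,p}$. Let
$\CN=-\Delta+\langle x,\nabla\rangle$ and $P_t=e^{-t\CN}$. Throughout,
$1/p+1/q=1$. On $\CC^N$ we write $\partial_j=\partial/\partial z_j$ and
$$
 D=\sum_j\partial_j^2,\qquad\bar D=\sum_j\bar\partial_j^{\,2}.
$$
In Sections 3.1 and 3.2 we assume $1<p\le2$. The constants $C$ there may depend
on all the data, since they do not enter the final inequalities.

\subsection{A lemma on entire functions}
We use H\"ormander's estimate in the following form \cite{Ho},
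\cite[Chapter VIII, \S6]{De}. Let $\psi$ be smooth and strictly
plurisubharmonic on $\CC^N$, and let $\beta=\sum\beta_jd\bar z_j$ be a smooth
$\bar\partial$-closed form. Suppose that
$|\sum\beta_j\bar\xi_j|^2\le\Theta\sum(\partial_j\bar\partial_k\psi)\xi_j\bar\xi_k$
for all $\xi\in\CC^N$, where $\int\Theta e^{-\psi}<\infty$. Then
$\bar\partial v=\beta$ has a solution with
$\int|v|^2e^{-\psi}\le\int\Theta e^{-\psi}$. The idea of applying this estimate
to a second variation is Berndtsson's \cite{Be}. Its use with the weight
$|f|^{p-2}$ follows Berndtsson and P\u aun \cite{BP}.

Fix $\delta>0$, and let $\nu$ be the probability density on $\CC^N$ proportional
to $\exp(-\sqrt{1+\|z\|^2/\delta^2})$. It is log-concave, each of its
derivatives is bounded by a multiple of $\nu$, and
$\nu(z+a)\le e^{\|a\|/\delta}\nu(z)$. Let $\CA$ be the space of entire functions
in $L^p(\nu)$. By the mean value inequality,
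\begin{equation}\label{eq:growth}
 |f(z)|\le Ce^{C\|z\|}\|f\|_{L^p(\nu)},\qquad f\in\CA,
\end{equation}
and the derivatives of $f$ obey similar bounds. We call a smooth log-concave
function $m$ on $\CC^N$ \emph{admissible} if $m\ge\nu/C$ and if $m$ and each of
its derivatives is bounded by a multiple of $\nu$.

\begin{lem}\label{lem:dbar}
Let $m$ be admissible and $f\in\CA$, $f\not\equiv0$. Then there is an entire
function $u$ with $\int|f|^{p-2}|u|^2m<\infty$ such that
$$
 \CQ(u):=\int\Big[\frac{p^2}4|f|^{p-2}|u|^2m
 +p\,|f|^{p-2}\re\big(\bar fu\,\bar Dm\big)+|f|^pD\bar Dm\Big]\le0 .
$$
\end{lem}

\begin{proof}
For $0<\ve<1$ let $W(\zeta)=\phi(|\zeta|^2)$, $\zeta\in\CC$, where
$$
 \phi(0)=0,\qquad\phi'(s)=\frac p2\cdot\frac{(s+\ve)^{p/2}-\ve^{p/2}}s .
$$
Then $W$ is smooth and
$\Omega:=W_{\zeta\bar\zeta}=\frac{p^2}4(|\zeta|^2+\ve)^{p/2-1}$. Because
$p\le2$, the function $\chi=-\log\Omega$ is subharmonic. Let
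$\tilde m=me^{-\ve\|z\|^2}$. Using $\phi'(s)\le\frac p2(s+\ve)^{p/2-1}$ and the
admissibility of $m$, we find
\begin{equation}\label{eq:unif}
 0\le W\le|\zeta|^p,\quad|W_\zeta|^2\le|\zeta|^p\Omega,\quad
 |D\tilde m|^2\le Cm\tilde m,\quad|D\bar D\tilde m|\le Cm,
\end{equation}
with $C$ independent of $\ve$. From now on $W$, $\Omega$, $\chi$ and their
derivatives are evaluated at $\zeta=f(z)$. For entire $u\in L^2(\Omega\tilde m)$
define
$$
 \CQ_\ve(u)=\int\big[\Omega|u|^2\tilde m+2\re(W_\zeta u\,\bar D\tilde m)+WD\bar D\tilde m\big].
$$
With $G=\sum_j(\partial_jf)^2$, the chain rule gives
\begin{align*}
 \bar D(W_\zeta u)&=u\big(\Omega\,\overline{Df}+\Omega_{\bar\zeta}\bar G\big),\\
 D\bar DW&=\Omega|Df|^2+2\re\big(\Omega_{\bar\zeta}\bar G\,Df\big)+\Omega_{\zeta\bar\zeta}|G|^2 .
\end{align*}
We may integrate by parts, because $f$ and its derivatives grow at most
exponentially, $\tilde m$ has Gaussian decay, and no derivative falls on $u$.
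Since $\Omega_{\bar\zeta}=-\chi_{\bar\zeta}\Omega$ and
$\Omega_{\zeta\bar\zeta}=(|\chi_\zeta|^2-\chi_{\zeta\bar\zeta})\Omega$, the result is
\begin{equation}\label{eq:square}
 \CQ_\ve(u)=\int\Big[\,|u+Df-\chi_\zeta G|^2-\chi_{\zeta\bar\zeta}|G|^2\Big]\Omega\tilde m .
\end{equation}

Write $\Omega\tilde m=e^{-\psi}$. Then $\psi=\chi-\log m+\ve\|z\|^2$ is strictly
plurisubharmonic, and its Levi form is at least
$\chi_{\zeta\bar\zeta}|\sum\xi_j\partial_jf|^2$. Hence the form
$\beta=\bar\partial(\chi_\zeta G)=\chi_{\zeta\bar\zeta}G\,\overline{\partial f}$
satisfies the hypothesis of H\"ormander's estimate with
$\Theta=\chi_{\zeta\bar\zeta}|G|^2$. If $v$ is the resulting solution, then
$u_\ve=\chi_\zeta G-v-Df$ is entire and lies in $L^2(\Omega\tilde m)$. By
\eqref{eq:square}, $\CQ_\ve(u_\ve)\le0$.

Let $S_\ve=\int\Omega|u_\ve|^2\tilde m$. By \eqref{eq:unif} and the
Cauchy--Schwarz inequality, $S_\ve\le C\sqrt{S_\ve}+C$, so $S_\ve$ is bounded.
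Along a sequence $\ve\to0$, the functions $u_\ve$ therefore converge locally
uniformly to an entire function $u$. Fatou's lemma applies to the first term of
$\CQ_\ve(u_\ve)$, and dominated convergence to the third. The second term
converges on every ball, and its part over $\|z\|>R$ is at most
$C(S_\ve\int_{\|z\|>R}|f|^pm)^{1/2}$. Thus
$\CQ(u)\le\liminf\CQ_\ve(u_\ve)\le0$.
\end{proof}

\subsection{The direct theorem}
Let $X$ have the law $\gamma$. Let $Z$ be an independent standard complex
Gaussian vector, so that $\EE Z_j^2=0$ and $\EE|Z_j|^2=1$. For complex $w$ with
$|w|\le1$ put
$$
 X_w=wX+\sqrt{1-|w|^2}\,Z .
$$
The following Schwarz lemma is the central step of the paper.

\begin{thm}\label{thm:schwarz}
Let $1<p\le2$, and let $g\in L^q(\gamma)$ be orthogonal to $\Pi_{n-1}$. For
every polynomial $f$ and $|w|\le1$,
$$
 \big|\EE f(wX)g(X)\big|\le|w|^n\,\|g\|_{\gamma,q}\,\big(\EE|f(X_w)|^p\big)^{1/p}.
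$$
\end{thm}

\begin{proof}
Let $\Xi$ have the density $\nu$ and be independent of $X$ and $Z$. The density
of $X_w+\Xi$ is $m_w(z)=\EE\nu(z-X_w)$. It is log-concave by Pr\'ekopa's
theorem. It is admissible with constants uniform in $|w|\le1$, and it is
continuous in $w$. The characteristic function of $X_w$ is
$$
 \EE\exp\Big(i\re\sum_j\bar\xi_j(X_w)_j\Big)
 =\exp\Big(-\frac14\|\xi\|^2-\frac14\re\Big(w^2\sum_j\bar\xi_j^{\,2}\Big)\Big).
$$
Consequently, for $|w|<1$,
\begin{equation}\label{eq:flow}
 \partial_wm_w=wDm_w,\qquad\partial_{\bar w}m_w=\bar w\bar Dm_w,\qquad
 \partial_w\partial_{\bar w}m_w=|w|^2D\bar Dm_w .
\end{equation}
In particular, each derivative of $m_w$ in $w$ and $\bar w$ is bounded by a
multiple of $\nu$.

For $f\in\CA$ let $\Phi_w(f)=w^{-n}\EE f(wX)g(X)$. By \eqref{eq:growth} and the
orthogonality of $g$, this is an entire function of $w$. We claim that
\begin{equation}\label{eq:claim}
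 |\Phi_w(f)|\le\|g\|_{\gamma,q}\|f\|_{L^p(m_w)},\qquad f\in\CA,\quad|w|\le1 .
\end{equation}
The theorem follows from this by letting $\delta\to0$. For $|w|=1$ the claim is
a consequence of H\"older's inequality. Indeed,
$\EE|f(wX)|^p\le\EE|f(wX+\Xi)|^p$, since $|f|^p$ is plurisubharmonic and
$e^{i\theta}\Xi$ has the same law as $\Xi$.

Suppose that \eqref{eq:claim} fails. Then, for small $\eta>0$, the supremum of
$$
 R(w,f)=e^{\eta|w|^2}\,|\Phi_w(f)|\big/\|f\|_{L^p(m_w)}
$$
over $|w|\le1$ and $0\ne f\in\CA$ exceeds $e^\eta\|g\|_{\gamma,q}$. The
supremum is finite and attained. To see this, normalize a maximizing sequence
so that the denominator is $1$. By \eqref{eq:growth} and Montel's theorem, a
subsequence converges locally uniformly. Dominated convergence applies to the
numerator and Fatou's lemma to the denominator. Let $(w_0,f)$ be a maximizer.
Necessarily $|w_0|<1$ and $\Phi_{w_0}(f)\ne0$.

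Let $u$ be given by Lemma \ref{lem:dbar} for $f$ and $m=m_{w_0}$. H\"older's
inequality gives
$\int|u|^pm\le(\int|f|^{p-2}|u|^2m)^{p/2}(\int|f|^pm)^{1-p/2}$, so $u\in\CA$.
Put
$$
 \tau=w-w_0,\qquad f_w=f+\tau w_0u,\qquad I(w)=\int|f_w|^pm_w .
$$
Since $\big||1+\zeta|^p-1-p\re\zeta\big|\le C|\zeta|^2$ for all $\zeta\in\CC$,
we have, wherever $f\ne0$,
$$
 |f_w|^p=|f|^p+p|f|^{p-2}\re(\tau w_0\bar fu)+r_\tau,\qquad
 |r_\tau|\le C|\tau|^2|f|^{p-2}|u|^2 .
$$
The mean of $r_\tau/\ve^2$ over the circle $|\tau|=\ve$ tends to
$\frac{p^2}4|w_0|^2|f|^{p-2}|u|^2$ as $\ve\to0$. Expanding $m_w$ to second order
by \eqref{eq:flow} and using dominated convergence, we find that the mean of
$I$ over this circle is
$$
 I(w_0)+\ve^2|w_0|^2\CQ(u)+o(\ve^2)\le I(w_0)+o(\ve^2).
$$
By Jensen's inequality, the mean of $\log I$ is at most $\log I(w_0)+o(\ve^2)$.
The function $w\mapsto\Phi_w(f_w)$ is holomorphic and does not vanish at $w_0$,
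so the logarithm of its modulus is harmonic near $w_0$. Therefore the mean of
$\log R(w,f_w)$ over the circle is at least
$\log R(w_0,f)+\eta\ve^2+o(\ve^2)$. This contradicts the maximality of
$(w_0,f)$.
\end{proof}

\begin{thm}\label{thm:heat}
Let $2\le q<\infty$, and let $g\in L^q(\gamma)$ be orthogonal to $\Pi_{n-1}$.
In every dimension $N$ and for every $t\ge0$,
$$
 \|P_tg\|_{\gamma,q}\le\Big(1+\frac2q(e^{2t}-1)\Big)^{-n/2}\|g\|_{\gamma,q}
 \le e^{-2nt/q}\|g\|_{\gamma,q}.
$$
\end{thm}

\begin{proof}
Let $F$ be a polynomial, $F_s=P_sF$, $b(s)=\frac2q(e^{2s}-1)$ and
$Y_s=X+\sqrt{b(s)}\,Z$. We first show that
\begin{equation}\label{eq:hyp}
 \EE|F_t(Y_t)|^p\le\EE|F(X)|^p .
\end{equation}
This is a case of complex hypercontractivity (see \cite{Ja}), and it has a
short proof. Let $W(\zeta)=(|\zeta|^2+\ve)^{p/2}$, for which
$|W_{\zeta\zeta}|\le\frac{2-p}pW_{\zeta\bar\zeta}$. Gaussian integration by parts
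reads $\EE[z_j\varphi]=\EE[\partial_j\varphi+(1+b)\bar\partial_j\varphi]$ at
$z=Y_s$. Together with $\frac d{ds}F_s=DF_s-\sum z_j\partial_jF_s$, it gives
$$
 \frac d{ds}\EE W(F_s(Y_s))=(b'-2-2b)\,\EE\Big[W_{\zeta\bar\zeta}\sum_j|\partial_jF_s|^2\Big]
 -2\re\EE\Big[W_{\zeta\zeta}\sum_j(\partial_jF_s)^2\Big].
$$
The right side is nonpositive, because $b'-2-2b=-2(2-p)/p$. Letting $\ve\to0$
proves \eqref{eq:hyp}.

Now apply Theorem \ref{thm:schwarz} with $w=(1+b(t))^{-1/2}$ and
$f(z)=F_t(z/w)$. Since $X_w/w=Y_t$, we obtain
$|\int F\,P_tg\,d\gamma|\le w^n\|g\|_{\gamma,q}\|F\|_{\gamma,p}$. Polynomials
are dense in $L^p(\gamma)$, and the first inequality follows. The second
follows from the concavity of the logarithm.
\end{proof}

\subsection{Two examples}
Both examples are sums of many independent copies of a function of one
variable. The $L^p$ norm of such a sum involves both the $L^p$ and the $L^2$
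norm of the summand, as in Rosenthal's inequality \cite{Ro}. This produces a
weight with a corner. Corners are known to cause logarithmic factors in
weighted polynomial inequalities; see Nevai and Totik \cite{NT} for
$e^{-|x|}$.

Here $c$ and $C$ are positive constants depending only on $p$. For large $a$ put
$$
 u=u(x)=\frac{x^2-a^2}2,\qquad I_a=[a,a+1/a],\qquad N=\lceil ae^{a^2/2}\rceil .
$$
On the real line, $N\,d\gamma$ is comparable to $e^{-u}a\,dx$, and $0\le u\le2$
on $I_a$. The number of coordinates of $X\in\RR^N$ that fall in $I_a$ is thus a
binomial variable with mean comparable to $1$.

\begin{prop}\label{prop:exB}
Let $1<p<2$. For every large $n$ there are $N$ and nonzero real polynomials
$S_1,S_2\in\Pi_n$ on $\RR^N$ such that
$$
 \|\nabla S_1\|_{\gamma,p}\ge c\sqrt n\log n\,\|S_1\|_{\gamma,p},\qquad
 \|\CN S_2\|_{\gamma,p}\ge c\,n(\log n)^2\|S_2\|_{\gamma,p}.
$$
\end{prop}

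\begin{proof}
Fix $s\in(p,2)$ and $\ve>0$ with $\frac12<\frac1s-\frac{\pi\ve}2$ and
$\frac1s+\frac{\pi\ve}2<\frac1p$. Let $m$ be the largest even integer with
$3m\le n$, let $a^2=sm$, and define
$$
 P(x)=\Big(\frac xa\Big)^m\prod_{k=1}^m\Big(1+\frac{i\ve u}k\Big),\qquad
 S=\sum_{j=1}^N\Big(P(x_j)-\int P\,d\gamma\Big).
$$
We have $(x/a)^m=(1+2u/a^2)^{m/2}\le e^{u/s}$ and
$\prod_k(1+y^2/k^2)\le e^{\pi|y|}$. Hence $|P|\le e^{u/s+\pi\ve|u|/2}$. It
follows that $|P|^pe^{-u}\le e^{-c|u|}$ where $u\ge0$, and
$|P|^2e^{-u}\le e^{-c|u|}$ where $u<0$. Since $|u|\ge a\big||x|-a\big|/2$,
$$
 N\int_{u\ge0}|P|^pd\gamma+N\int_{u<0}|P|^2d\gamma\le C .
$$
For independent $\xi_j$ of mean zero, the Marcinkiewicz--Zygmund inequality
says that $\|\sum\xi_j\|_p$ is comparable to $\|(\sum|\xi_j|^2)^{1/2}\|_p$. In
particular, $\|\sum\xi_j\|_p^p\le C\sum\|\xi_j\|_p^p$. Split $P$ according to
the sign of $u$ and center the two parts. Apply the last inequality to the part
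where $u\ge0$ and orthogonality in $L^2$ to the other. This gives
$\|S\|_{\gamma,p}\le C$.

On $I_a$ we have $|P|\ge1$ and
$$
 \frac{P'}P=\frac mx+i\ve x\sum_{k=1}^m\frac1{k+i\ve u}=i\ve a\log m+O(a),
 \qquad\Big(\frac{P'}P\Big)'=O(a^2).
$$
Thus $|P'|\ge ca\log m$ and $|\CN P|\ge ca^2(\log m)^2$ on $I_a$. With
probability at least $c$, some coordinate lies in $I_a$. Hence
$\|\nabla S\|_{\gamma,p}\ge ca\log m$. The Marcinkiewicz--Zygmund inequality
for $\CN S=\sum_j\CN P(x_j)$ gives $\|\CN S\|_{\gamma,p}\ge ca^2(\log m)^2$. For
each of $S_1$ and $S_2$ take the real or the imaginary part of $S$.
\end{proof}

\begin{prop}\label{prop:exJ}
Let $2<p<\infty$. For every large $n$ there are $N$ and a real
$f\in C^\infty(\RR^N)$, bounded together with each of its derivatives, such that
$$
 E_n(f)_{\gamma,p}\ge c,\qquad
 \|\CN^kf\|_{\gamma,p}\le C_k\Big(\frac n{(\log n)^2}\Big)^k,\quad k=0,1,2,\ldots.
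$$
\end{prop}

\begin{proof}
Fix a real $\psi\in C_c^\infty(0,1)$ with $\int\psi^2dx=1$. Let
$\varphi(x)=\psi(a(x-a))$ and $f=\sum_{j=1}^N\varphi(x_j)$. The function
$\CN^k\varphi$ is supported in $I_a$ and bounded by $C_ka^{2k}$. Hence
$\|\CN^kf\|_{\gamma,p}\le C_ka^{2k}$. We show that there is
$\eta=\eta(p)\in(0,1)$ such that, for large $a$,
\begin{equation}\label{eq:impl}
 n\ge4a^2\ \text{ and }\ E_n(f)_{\gamma,p}\le\eta\quad\Longrightarrow\quad
 \sqrt n\ge c\,a\log a .
\end{equation}
The proposition follows by taking $a$ to be a large multiple of
$\sqrt n/\log n$.

Let $F\in\Pi_n$ satisfy $\|f-F\|_{\gamma,p}\le\eta$. By averaging, we may take
$F$ symmetric in its variables. The map
$g\mapsto(\EE[g\,|\,x_j]-\EE g)_{j\le N}$ has norm at most $1$ from $L^2$ to
$\ell^2(L^2)$ and at most $2$ from $L^\infty$ to $\ell^\infty(L^\infty)$. By
interpolation, it has norm at most $2$ from $L^p$ to $\ell^p(L^p)$. Applying it
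to $f-F$, we obtain a polynomial $P$ in one variable, of degree at most $n$,
with
$$
 N\int\big(|\varphi-P|^2+|\varphi-P|^p\big)d\gamma\le C\eta^2 .
$$
If $\eta$ is small, then $|P(x_0)|\ge1/2$ for some $x_0\in I_a$. Moreover,
$\|P\|_{\gamma,2}\le1$ for large $a$, and
\begin{equation}\label{eq:int}
 \int_\RR\big(|P|^2+|P|^p\big)e^{-u}a\,dx\le C .
\end{equation}

In either half plane, $\log|P|$ is bounded by its Poisson integral. Combine
this with the mean value inequality on the disc $|z-x_0|\le1/a$. The result is
\begin{equation}\label{eq:bal}
 -\log2\le\int_\RR\log|P(x_0+t/a)|\,K(t)\,dt,\qquad
 K(t)=\frac1{\pi^2}\iint_{|z|\le1}\frac{|\operatorname{Im}z|}{|t-z|^2}\,dA(z).
\end{equation}
The kernel $K$ is even and comparable to $(1+t^2)^{-1}$. Put $x=x_0+t/a$ and
$T=2a\sqrt n$.

If $|t|\ge T$, then $\sqrt n\le|x|\le2|t|/a$. For $k\le n$, the Hermite
polynomials satisfy $|H_k(x)|=|\EE(x+iX_1)^k|\le(2|x|)^k$. Therefore
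$$
 |P(x)|^2\le\sum_{k\le n}\frac{(2x)^{2k}}{k!}\le\Big(\frac{4ex^2}n\Big)^n
 \le\Big(\frac{Ct}T\Big)^{2n}.
$$
So the range $|t|\ge T$ contributes at most $Cn/T\le C\sqrt n/a$ to the
integral in \eqref{eq:bal}.

For $|t|\le T$ we use the inequality $\log y\le y^s$ with $y=|P|e^{-u/s}$, for
$s=2$ and for $s=p$. It gives
$$
 \log|P|\le V(u)+\big(|P|^2+|P|^p\big)e^{-u},\qquad V(u)=\min\{u/2,u/p\}.
$$
By \eqref{eq:int}, the second term contributes at most $C$. Since
$u=u(x_0)+x_0t/a+t^2/(2a^2)$, we have $V(u)\le V(x_0t/a)+1+t^2/(4a^2)$. The even
part of $V(y)$ is $-\frac12(\frac12-\frac1p)|y|$. Hence the first term
contributes at most $-c\log T+C+CT/a^2$. Altogether,
$c\log a\le C+C\sqrt n/a$, which proves \eqref{eq:impl}.
\end{proof}

\begin{cor}\label{cor:MN}
Let $1<q<\infty$. The inequality $\|\CN g\|_{\gamma,q}\ge c_qn\|g\|_{\gamma,q}$
holds for all $N$, all $n$ and all polynomials $g$ orthogonal to $\Pi_{n-1}$ if
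and only if $q\ge2$.
\end{cor}

\begin{proof}
For $q\ge2$, integrating Theorem \ref{thm:heat} in $t$ gives $c_q=2/q$. Let
$q<2$, and let $f$ be as in Proposition \ref{prop:exJ}. By duality and density
there is a polynomial $g_1$ orthogonal to $\Pi_n$ with $\|g_1\|_{\gamma,q}=1$
and $\int fg_1d\gamma\ge c$. For $g=\CN^{-1}g_1$ we get
$c\le\int g\,\CN f\,d\gamma\le Cn(\log n)^{-2}\|g\|_{\gamma,q}$, while
$\|\CN g\|_{\gamma,q}=1$.
\end{proof}

The corresponding inequality on the discrete cube implies the Gaussian one
\cite[Section 1.1]{EI3}. It is therefore also false for $1<q<2$.

\section{Best approximation on the unit sphere}

In this section $\kappa=0$, so that $\Lambda=d$ and $\mu_n=n(n+d-1)$. As
before, $\alpha=r/2$. We pass from $\RR^{d+1}$ to the sphere by homogeneous
extension. If $X$ is a standard Gaussian vector in $\RR^{d+1}$, then $\|X\|$ and
$X/\|X\|$ are independent, and
\begin{equation}\label{eq:chi}
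 \EE\|X\|^{s}=(d-1+s)\,\EE\|X\|^{s-2},\qquad s\ge0 .
\end{equation}

\begin{thm}\label{thm:favard}
Let $1<p\le2$, $r>0$ and $n\ge1$. If $f$ and $L^{r/2}f$ belong to $L^p(S^d)$,
then
$$
 E_{n-1}(f)_p\le\big((p-1)\mu_n\big)^{-r/2}\|L^{r/2}f\|_p .
$$
\end{thm}

\begin{proof}
Let $H$ be a spherical polynomial orthogonal to $\Pi_{n-1}$. Put $k=n/(q-1)$
and $g(x)=\|x\|^kH(x/\|x\|)$. Then $g$ is orthogonal to $\Pi_{n-1}$ in
$L^2(\gamma)$, and both $g$ and $g^*=|g|^{q-2}g$ belong to the Sobolev space
$W^{1,2}(\gamma)$. Theorem \ref{thm:heat} and H\"older's inequality give
$$
 \int(g-P_tg)\,g^*d\gamma\ge(1-e^{-2nt/q})\|g\|_{\gamma,q}^q .
$$
Dividing by $t$ and letting $t\to0$, we get
$\int\langle\nabla g,\nabla g^*\rangle d\gamma\ge\frac{2n}q\|g\|_{\gamma,q}^q$.
In polar coordinates, by \eqref{eq:chi}, this reads
$$
 \langle LH,|H|^{q-2}H\rangle+(q-1)k^2\|H\|_q^q\ge\frac{2n}q(d-1+qk)\|H\|_q^q .
$$
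Since $2/q\ge1/(q-1)=p-1$, our choice of $k$ yields
$$
 \langle LH,|H|^{q-2}H\rangle\ge\Big(\frac{2n(d-1)}q+\frac{n^2}{q-1}\Big)\|H\|_q^q
 \ge(p-1)\mu_n\|H\|_q^q .
$$
The same inequality applies to $e^{-tL}H$ for every $t$. Hence
$\|e^{-tL}H\|_q\le e^{-(p-1)\mu_nt}\|H\|_q$. Integrating against
$t^{\alpha-1}dt/\Gamma(\alpha)$ gives
$\|L^{-\alpha}H\|_q\le((p-1)\mu_n)^{-\alpha}\|H\|_q$. The polynomials $H$ are
dense in the annihilator of $\Pi_{n-1}$ in $L^q$. So $E_{n-1}(f)_p$ is the
supremum of $\langle f,H\rangle=\langle L^\alpha f,L^{-\alpha}H\rangle$ over
those $H$ with $\|H\|_q\le1$, and the theorem follows.
\end{proof}

\begin{rem}\label{rem:opt}
Let $Y=\re(x_1+ix_2)^n$. The alternating average over the $2n$ rotations of the
$(x_1,x_2)$ plane by multiples of $\pi/n$ fixes $Y$ and annihilates
$\Pi_{n-1}$. Thus $E_{n-1}(Y)_p=\|Y\|_p$ for every $p$. For all $d$ and $n$, the
constant in Theorem \ref{thm:favard} is therefore within the factor
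$(p-1)^{-r/2}$ of the best one. Also
$\omega_r(Y;t)_p\le c_r(t/\theta_n)^r\|Y\|_p$, so a direct theorem with a
uniform constant cannot hold at a step $o(\theta_n)$.
\end{rem}

\begin{prop}\label{prop:bern}
For $2\le p<\infty$ and $P\in\Pi_n$, $\|LP\|_p\le c_p\mu_n\|P\|_p$.
\end{prop}

\begin{proof}
By \cite[Theorem 1.2]{CCLZ}, real polynomials $F$ of degree at most $n$ satisfy
$\|\nabla F\|_{\gamma,p}\le2e\sqrt{2n/p}\,\|F\|_{\gamma,p}$ in every dimension.
Meyer's inequality \cite{Me} states that
$\|\CN^{1/2}F\|_{\gamma,p}\le c_p\|\nabla F\|_{\gamma,p}$, again in every
dimension. Using both twice, we get
$\|\CN F\|_{\gamma,p}\le c_pn\|F\|_{\gamma,p}$.

We may assume that $P$ is even or odd. It is then the restriction of a
homogeneous polynomial $F$ of some degree $k\le n$. If $k\le1$, then
$LP=\mu_kP$. Otherwise we use
$$
 kF-\CN F=\Delta F=\|x\|^{k-2}(\mu_kP-LP)(x/\|x\|).
$$
By \eqref{eq:chi} and the log-convexity of moments,
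$(\EE\|X\|^{pk}/\EE\|X\|^{pk-2p})^{1/p}\le d+1+pk$. Hence
$\|\mu_kP-LP\|_p\le c_pn(d+1+pk)\|P\|_p$, which proves the claim.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
Let $1<p<\infty$, $r>0$ and $\theta_n=\sqrt{d/(n(n+d-1))}$.
\begin{enumerate}
\item The direct estimate
$$
 E_{n-1}(f)_p\le c\,\omega_r(f;\theta_n)_p,\qquad f\in L^p(S^d),
$$
holds with $c$ independent of $d$, $n$ and $f$ if and only if $p\le2$. In that
case one can take $c=c_r(p-1)^{-r/2}$. For $p>2$ and large $n$, any constant
that serves for all $d$ is at least $c_{p,r}(\log n)^r$.
\item The inverse estimate
$$
 \omega_r(f;\theta_n)_p\le c\,\mu_n^{-r/2}\sum_{k=1}^nk^{-1}\mu_k^{r/2}E_{k-1}(f)_p,
 \qquad f\in L^p(S^d),
$$
holds with $c$ independent of $d$, $n$ and $f$ if and only if $p\ge2$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{thm:equiv}, $\omega_r(f;\theta_n)_p$ is equivalent to
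$K_r(f;\mu_n^{-1/2})_p$, with constants depending only on $r$. The positive
part of (1) thus follows from Theorem \ref{thm:favard} and
$E_{n-1}(f)_p\le\|f-g\|_p+E_{n-1}(g)_p$. The positive part of (2) follows from
Proposition \ref{prop:bern} and Lemma \ref{lem:inv}.

For the negative parts we let $d\to\infty$. Let $F$ be a smooth function on
$\RR^N$ whose derivatives have polynomial growth, and put
$F^{(d)}(x)=F(\sqrt d\,x_1,\ldots,\sqrt d\,x_N)$ for $x\in S^d$. Then
$$
 d^{-1}LF^{(d)}=\Big(\CN F+d^{-1}\sum_{i,j}y_iy_j\frac{\partial^2F}{\partial y_i\partial y_j}\Big)^{(d)}.
$$
The density of $y=\sqrt d\,(x_1,\ldots,x_N)$ is proportional to
$(1-\|y\|^2/d)_+^{(d-1-N)/2}$. It tends to the Gaussian density, and for large
$d$ it is bounded by $C_Ne^{-\|y\|^2/4}$. Consequently
\begin{equation}\label{eq:lim}
 d^{-k}\|L^kF^{(d)}\|_p\to\|\CN^kF\|_{\gamma,p},\qquad
 \liminf_{d\to\infty}E_n(F^{(d)})_p\ge E_n(F)_{\gamma,p}.
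\end{equation}
For the second relation, average a best approximation over the rotations that
fix the first $N$ coordinates. It takes the form $P_d^{(d)}$, where $P_d$ stays
in a bounded subset of the finite dimensional space of polynomials of degree at
most $n$ on $\RR^N$. Then pass to a convergent subsequence. Note also that
$\mu_n/d\to n$.

Let $p>2$ and take $f$ from Proposition \ref{prop:exJ}. We use \eqref{eq:lim},
and \eqref{eq:mom} with $s=dn/(\log n)^2$ and an integer $\beta'>\alpha$. For
large $d$ they give $E_{n-1}(f^{(d)})_p\ge c$ and
$$
 \omega_r(f^{(d)};\theta_n)_p\le C\mu_n^{-\alpha}\|L^\alpha f^{(d)}\|_p
 \le C(s/\mu_n)^\alpha\le C(\log n)^{-r}.
$$
This completes the proof of (1).

Let $p<2$, and suppose that the inverse estimate holds with a uniform constant.
Apply it to $P\in\Pi_n$ with an index $j>n$ in place of $n$. Since
$\mu_k\le k\mu_n/n$ for $k\le n$, we get
$$
 \mu_j^\alpha\|(I-T_{\theta_j})^\alpha P\|_p\le C\mu_n^\alpha\|P\|_p .
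$$
As $j\to\infty$, the left side tends to $2^{-\alpha}\|L^\alpha P\|_p$ by
\eqref{eq:G}. Iterating the resulting inequality and using \eqref{eq:mom} with
$s=\mu_n$, we obtain $\|LP\|_p\le C\mu_n\|P\|_p$ for all $d$, $n$ and
$P\in\Pi_n$. By \eqref{eq:lim}, this contradicts Proposition \ref{prop:exB}.
\end{proof}

\section{Best approximation on the unit ball and on the simplex}

Let $d\ge2$. On the unit ball $B^d$ and on the standard simplex $T^d$ of
$\RR^d$, consider the classical weights
$$
 W_\mu^B(x)=(1-\|x\|^2)^{\mu-1/2},\qquad
 W_\kappa^T(x)=\prod_{i=1}^{d+1}x_i^{\kappa_i-1/2},
$$
where $x_{d+1}=1-x_1-\dots-x_d$. Let $W$ be one of them. The orthogonal
polynomials of degree $n$ for $W$ are eigenfunctions of a second order
differential operator $D_W$, with eigenvalue $-e_n$ \cite[Sections 4 and 5]{X}.
Here
$$
 e_n=n(n+2\mu+d-1)\ \text{ on }B^d,\qquad
 e_n=n\Big(n+\sum_i\kappa_i+\frac{d-1}2\Big)\ \text{ on }T^d .
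$$
Norms and best approximations with respect to $W$ carry the index $W$.

\begin{thm}
Suppose that $2\mu$, respectively each $2\kappa_i$, is a nonnegative integer.
Let $r>0$ and $n\ge1$. If $1<p\le2$ and $f,(-D_W)^{r/2}f\in L^p(W)$, then
$$
 E_{n-1}(f)_{W,p}\le\big((p-1)e_n\big)^{-r/2}\|(-D_W)^{r/2}f\|_{W,p}.
$$
If $2\le p<\infty$ and $P\in\Pi_n$, then
$\|(-D_W)^{r/2}P\|_{W,p}\le c\,e_n^{r/2}\|P\|_{W,p}$, where $c$ depends only on
$p$ and $r$.
\end{thm}

\begin{proof}
For the ball, let $\pi$ be the projection of the unit sphere of
$\RR^d\times\RR^{2\mu+1}$ onto the first factor, and let $\Gamma=O(2\mu+1)$. For
the simplex, let $\pi(y)=(\|y_1\|^2,\ldots,\|y_d\|^2)$ on the unit sphere of
$\prod_{i=1}^{d+1}\RR^{2\kappa_i+1}$, and let $\Gamma=\prod_iO(2\kappa_i+1)$. In
both cases $\pi$ carries the normalized surface measure to the normalized
weight.

The $\Gamma$-invariant spherical polynomials of degree at most $n$ in the first
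case, and at most $2n+1$ in the second, are exactly the functions $P\circ\pi$
with $P\in\Pi_n$. Averaging over $\Gamma$ shows that orthogonal polynomials of
degree $n$ lift to spherical harmonics of degree $n$, respectively $2n$. It also
shows that $E_{n-1}(f)_{W,p}$ equals $E_{n-1}(f\circ\pi)_p$, respectively
$E_{2n-1}(f\circ\pi)_p$. On lifted functions, $L$ acts as $-D_W$, respectively
$-4D_W$. The assertions now follow from Theorem \ref{thm:favard}, and from
Proposition \ref{prop:bern} together with \eqref{eq:mom}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDD} E. Belinsky, F. Dai and Z. Ditzian,
Multivariate approximating averages,
\textit{J. Approx. Theory} \textbf{125} (2003), 85--105.

\bibitem{Be} B. Berndtsson,
Subharmonicity properties of the Bergman kernel and some other functions
associated to pseudoconvex domains,
\textit{Ann. Inst. Fourier} \textbf{56} (2006), 1633--1662.

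\bibitem{BP} B. Berndtsson and M. P\u aun,
Bergman kernels and the pseudoeffectivity of relative canonical bundles,
\textit{Duke Math. J.} \textbf{145} (2008), 341--378.

\bibitem{CCLZ} F. Chen, S. Chewi, J. Lu and M. S. Zhang,
Sharp Gaussian divergence and Bernstein--Markov inequalities,
arXiv:2609.32851.

\bibitem{DDT} F. Dai, Z. Ditzian and S. Tikhonov,
Sharp Jackson inequalities,
\textit{J. Approx. Theory} \textbf{151} (2008), 86--112.

\bibitem{DX} F. Dai and Y. Xu,
\textit{Approximation Theory and Harmonic Analysis on Spheres and Balls},
Springer, New York, 2013.

\bibitem{De} J.-P. Demailly,
\textit{Complex Analytic and Differential Geometry},
online book, Institut Fourier, Grenoble, 2012.

\bibitem{EI1} A. Eskenazis and P. Ivanisvili,
Dimension independent Bernstein--Markov inequalities in Gauss space,
\textit{J. Approx. Theory} \textbf{253} (2020), 105377.

\bibitem{EI2} A. Eskenazis and P. Ivanisvili,
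Polynomial inequalities on the Hamming cube,
\textit{Probab. Theory Related Fields} \textbf{178} (2020), 235--287.

\bibitem{EI3} A. Eskenazis and P. Ivanisvili,
Sharp growth of the Ornstein--Uhlenbeck operator on Gaussian tail spaces,
arXiv:2011.01359.

\bibitem{HMO} S. Heilman, E. Mossel and K. Oleszkiewicz,
Strong contraction and influences in tail spaces,
\textit{Trans. Amer. Math. Soc.} \textbf{369} (2017), 4843--4863.

\bibitem{Ho} L. H\"ormander,
$L^2$ estimates and existence theorems for the $\bar\partial$ operator,
\textit{Acta Math.} \textbf{113} (1965), 89--152.

\bibitem{Ja} S. Janson,
On complex hypercontractivity,
\textit{J. Funct. Anal.} \textbf{151} (1997), 270--280.

\bibitem{Kam} A. I. Kamzolov,
On Riesz's interpolational formula and Bernshtein's inequality for functions on
homogeneous spaces,
\textit{Math. Notes} \textbf{15} (1974), 576--582.

\bibitem{Ko} E. Kosov,
Dimension-free Markov--Bernstein inequalities for product measures,
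arXiv:2606.13575.

\bibitem{MN} M. Mendel and A. Naor,
Nonlinear spectral calculus and super-expanders,
\textit{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{119} (2014), 1--95.

\bibitem{Me} P.-A. Meyer,
Transformations de Riesz pour les lois gaussiennes,
\textit{S\'eminaire de Probabilit\'es XVIII}, Lecture Notes in Math.
\textbf{1059}, Springer, 1984, 179--193.

\bibitem{NT} P. Nevai and V. Totik,
Weighted polynomial inequalities,
\textit{Constr. Approx.} \textbf{2} (1986), 113--127.

\bibitem{NS} D. J. Newman and H. S. Shapiro,
Jackson's theorem in higher dimensions,
in \textit{On Approximation Theory} (Oberwolfach, 1963), Birkh\"auser, Basel,
1964, 208--219.

\bibitem{Ro} H. P. Rosenthal,
On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random
variables,
\textit{Israel J. Math.} \textbf{8} (1970), 273--303.

\bibitem{Rus} Kh. P. Rustamov,
On approximation of functions on the sphere,
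\textit{Russian Acad. Sci. Izv. Math.} \textbf{43} (1994), 311--329.

\bibitem{So} A. Solyanik,
On best approximation and estimates of Bohr--Favard type on the sphere for
functions with bounded Laplacian,
arXiv:2610.14811.

\bibitem{X} Y. Xu,
Weighted approximation of functions on the unit sphere,
\textit{Constr. Approx.} \textbf{21} (2005), 1--28; arXiv:math/0312525.

\end{thebibliography}
\end{document}
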